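\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{df}{Definition}[section]
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}
\newtheorem{lm}[df]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newenvironment{pf}[1][Proof]{\noindent{\it #1.} }{\hfill$\Box$\medskip}

\begin{document}
\title{\bf Motion of a Rough Vortex Filament \\ on a Slanted Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Localized Induction Equation for a filament whose ends slide on two planes. Aiki proved unique global solvability for tangent vectors in $H^3$. We prove global existence, unconditional uniqueness, and continuous dependence in $H^\sigma$ for every $\sigma\ge1/2$, including the scaling-critical exponent, and we show that continuous dependence fails for every $\sigma<1/2$. We also determine all rectifiable filaments to which the flow extends continuously: they are exactly those which, after reflection in the planes, never retrace themselves.
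\end{abstract}

\section{Introduction and Problem Setting}

In the localized induction approximation, a thin vortex tube in an ideal fluid is replaced by a curve which moves along its binormal at a speed equal to its curvature. This paper concerns the initial-boundary value problem
\begin{equation}\label{slant}
\left\{\begin{array}{ll}
x_t=x_s\times x_{ss}, & s\in I,\ t>0,\\[1mm]
x(s,0)=x_0(s), & s\in I,\\[1mm]
x_s(0,t)=a,\quad x_s(1,t)=e_3, & t>0.
\end{array}\right.
\end{equation}
Here $I=(0,1)$, the filament $x(s,t)\in\R^3$ is parametrized by arc length $s$, $a$ is a given unit vector, and $e_1,e_2,e_3$ is the standard basis. The equation is the Localized Induction Equation (LIE). The ends slide on two fixed planes with normals $a$ and $e_3$. The tangent vector $v=x_s$ satisfies the Schr\"odinger map equation
\begin{equation}\label{vslant}
v_t=(v\times v_s)_s,\qquad v(0,t)=a,\quad v(1,t)=e_3,
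\end{equation}
whose scaling-critical Sobolev space is $H^{1/2}$. We ask how rough the initial filament may be.

Solvability of the LIE in smooth Sobolev classes was studied by Nishiyama and Tani \cite{NT}, and in the half space by Aiki and Iguchi \cite{AI}. Aiki \cite{A1} proved that (\ref{vslant}) has a unique global solution for compatible data in $H^{l+3}(I)$, $l=0,1,\dots$. In \cite{A2} he related these solutions to the cubic Schr\"odinger equation through the transformation of Hasimoto \cite{Ha}. That transformation loses one derivative, so Bourgain's $L^2$ theory \cite{B} for the periodic cubic equation does not reach below $v\in H^1$.

For periodic Schr\"odinger maps, uniqueness is known in $H^2$ by Chang, Shatah, and Uhlenbeck \cite{CSU} and McGahagan \cite{Mc}. Jerrard and Smets \cite{JS} proved $L^2$ stability, modulo shifts of $s$, around solutions in $H^3$. They also pointed out the gap between criticality at $H^{1/2}$, existence at $H^1$, and well-posedness at $H^2$. We know of no later work closing this gap, either on the circle or for (\ref{slant}). For the half-wave maps equation, well-posedness in $H^{1/2}$ was recently proved by G\'erard and Lenzmann \cite{GL}. Among rougher filaments, Banica and Vega \cite{BV} constructed evolutions of certain infinite polygonal lines, and de la Hoz and Vega \cite{HV} studied regular polygons.

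We close the gap for (\ref{slant}), and we give a necessary and sufficient condition for continuity of the flow at an arbitrary rectifiable filament. The proof compares a solution with its iterated Darboux transforms. It follows the idea of the method of commuting flows of Killip and Vi\c san \cite{KV}, with a discrete map in place of the approximating flow. Darboux transformations were used as a discrete LIE by Hoffmann \cite{Ho} and by Pinkall, Springborn, and Weissmann \cite{PSW}; see also Tabachnikov \cite{Tab}. Like Jerrard and Smets, we test the equation with line integrals. Ours use a spectral substitute for the arc length, and the resulting error is bounded by a conserved quantity.

Section 2 contains the notations and the main theorems. Section 3 treats the associated linear problem, and Section 4 the Darboux approximation. We prove solvability in Section 5 and the negative results in Section 6.

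\section{Function Spaces, Notations, and Main Theorems}

Let $X$ be the set of curves $x\in H^1(I)$ with $|x_s|=1$ almost everywhere, with the metric of $H^1(I)$. For a unit vector $b$, let $R_b$ be the rotation by $\pi$ about $b$. We always extend $v=x_s$ to $\R$ by
\[
v(-s)=R_av(s),\qquad v(2-s)=R_{e_3}v(s),
\]
and extend $x$ as a primitive of $v$. Geometrically, the filament is reflected repeatedly in the two planes. With $R=R_{e_3}R_a$ we have
\begin{equation}\label{qp}
v(s+2)=Rv(s).
\end{equation}

Let $X^\infty$ consist of the $x\in X$ whose extension is smooth and satisfies $v(0)=a$, $v(1)=e_3$. It is dense in $X$: approximate $v$ by step functions and smooth the jumps. For $\sigma\ge1/2$, let $X^\sigma$ be the completion of $X^\infty$ in the metric
\[
|x(0)-y(0)|+\|x_s-y_s\|_{H^\sigma(-1,2)}.
\]
Mollifying $v$ with an even kernel and normalizing shows that, for $\sigma>1/2$, $X^\sigma$ consists of the curves with $v\in H^\sigma_\loc(\R)$, $v(0)=a$, and $v(1)=e_3$. Near $s=0$, the component of $v$ orthogonal to $a$ is odd and determines $v$, and similarly near $s=1$. This gives the following descriptions.
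\begin{itemize}
\item For $1/2<\sigma<5/2$, $X^\sigma$ is defined by $v\in H^\sigma(I)$, $v(0)=a$, $v(1)=e_3$.
\item $X^3$ is defined by $v\in H^3(I)$, the boundary conditions, and $v\times v_{ss}=0$ at $s=0,1$.
\item $X^{1/2}$ contains every $x\in X$ with $v\in H^{1/2}(I)$ which satisfies the boundary conditions in the Lions--Magenes sense,
\[
\int_0^1\Big(\frac{|v-a|^2}{s}+\frac{|v-e_3|^2}{1-s}\Big)ds<\infty .
\]
\end{itemize}

\begin{df}\label{sol}
A solution of {\rm(\ref{slant})} on a time interval $J$ is a map $x\in C(J;X^{1/2})$ such that $x_t=v\times v_s$ in the sense of distributions for $s\in I$, and $a\cdot x(0,t)$ and $e_3\cdot x(1,t)$ are independent of $t$.
\end{df}

The last condition keeps the ends on their planes. It is automatic in $C(J;X^1)$, because $\varepsilon^{-1}\int_0^\varepsilon|a\cdot x_t|\,ds\le\|v_s\|^2_{L^2(0,\varepsilon)}$.

We use the case $l=0$ of \cite[Theorem 2.2]{A1}: for $x_0\in X^3$, problem (\ref{vslant}) has a solution $v\in C([0,\infty);H^3(I))\cap C^1([0,\infty);H^1(I))$ with $v(0)=x_{0s}$ and $|v|=1$. Then $x=x_0+\int_0^tv\times v_s\,dt$ solves (\ref{slant}). If $P$ is a plane reflection fixing $a$ and $e_3$, the map $x(s,t)\mapsto Px(s,-t)$ preserves solutions. So these solutions exist for all $t\in\R$, and we need only give proofs for $t\ge0$.

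\begin{Th}\label{TH1}
{\rm(i)} Let $\sigma\ge1/2$. For every $x_0\in X^\sigma$, problem {\rm(\ref{slant})} has a solution $x\in C(\R;X^\sigma)$. It is unique among all solutions in the sense of Definition {\rm\ref{sol}}. The map $x_0\mapsto x$ is continuous from $X^\sigma$ to $C([-T,T];X^\sigma)$ for every $T>0$. If $\sigma<1$, the orbit $\{v(t):t\in\R\}$ is relatively compact in $H^\sigma(I)$.

{\rm(ii)} There are $x_0^j\in X^\infty$ which converge in $H^{\sigma+1}(I)$ for every $\sigma<1/2$, but for which the tangent vectors of the solutions do not converge in $C([0,T];L^2(I))$ for any $T>0$.
\end{Th}

The obstruction below $H^{1/2}$ is geometric. The next definition is that of a tree-like path in Hambly and Lyons \cite{HL}.

\begin{df}
Let $x\in X$. An interval $[p,q]\subset\R$, $p<q$, is a fold of $x$ if there is a Lipschitz function $h\ge0$ on $[p,q]$ with $h(p)=h(q)=0$ and
\[
|x(s)-x(s')|\le h(s)+h(s')-2\min_{[s,s']}h\qquad(p\le s\le s'\le q).
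\]
We write $X_*$ for the set of $x\in X$ without folds.
\end{df}

The simplest fold is an arc traversed forward and then immediately backward. Every fold contains arbitrarily short folds. Indeed, $h$ is not constant on any interval, so the component of $\{h>\max h-\varepsilon\}$ around a maximum point shrinks to that point, and its closure is a fold. As $x(p)=x(q)$ on a fold, every curve whose extension is locally injective belongs to $X_*$.

\begin{Th}\label{TH2}
Let $x_0\in X$ and $T>0$. Let $x_0^j\in X^\infty$ converge to $x_0$ in $H^1(I)$, and let $x^j$ be the corresponding solutions. Then $x^j$ converges in $C([0,T];H^1(I))$ if and only if $x_0$ has no fold.

For $x_0\in X_*$ the limit is independent of the sequence. The limits define a jointly continuous group $(S_t)_{t\in\R}$ on $X_*$, which is a dense $G_\delta$ subset of $X$ containing $X^{1/2}$.
\end{Th}

For example, a straight segment that is parallel to neither plane belongs to $X_*$. Suitable segments extend to the regular polygons, so each regular polygon has a canonical evolution for all time, the limit of all its symmetric smoothings. Outside $X^{1/2}$ we assert uniqueness only in this sense of limits, since $v\times v_s$ need not be defined there.

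\section{The associated linear problem}

\subsection{Calculus in $H^{1/2}$}

Fix $J=[0,T]$. Let $\cA$ be the space of locally bounded functions in $C(J;H^{1/2}_\loc(\R))$. By dominated convergence in the Gagliardo seminorm, products and smooth compositions are continuous in $H^{1/2}_\loc$ on sets bounded in $L^\infty_\loc$. In particular, $\cA$ is an algebra.

For $f,g\in\cA$, define $fg_s$ by $\langle fg_s,\varphi\rangle=\langle g_s,f\varphi\rangle$. This is a continuous bilinear map from $H^{1/2}_\loc\times H^{1/2}_\loc$ to $H^{-1}_\loc$. Let $\cB$ be the span of these products. Mollification shows that $h\cdot(fg_s)=(hf)g_s$ is a well-defined action of $\cA$ on $\cB$, and that the Leibniz and chain rules hold for $\partial_s:\cA\to\cB$. These products remain jointly continuous when the factors are evaluated at different times.

Finally, set
\[
\cC=\{f\in\cA:\ f_s\in\cA,\ f_t\in\cB\}\subset C(J;H^1_\loc)\cap C^1(J;H^{-1}_\loc).
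\]
Since $H^1_\loc$ acts continuously on $H^{-1}_\loc$, difference quotients give the Leibniz and chain rules for $\partial_t$ on $\cC$. If $f,g\in\cC$ and $g$ equals a fixed constant near each end of an interval $K\subset\R$, then
\begin{equation}\label{var}
\frac{d}{dt}\int_Kfg_s\,ds=\int_K(f_tg_s-f_sg_t)\,ds .
\end{equation}
This follows because $\int_Kf(t_1)g_s(t_2)\,ds$ has continuous partial derivatives in $t_1$ and $t_2$.

We call $x\in\cC$ a {\it quasi-periodic solution} if $v=x_s$ satisfies $|v|=1$ and (\ref{qp}), and $x_t=v\times v_s$ for $s\in\R$. Then $x_t\times v=v_s$, and so
\begin{equation}\label{key}
(b\cdot v)x_t-(b\cdot x_t)v=b\times v_s\qquad(b\in\cA).
\end{equation}

The extension of a solution of (\ref{slant}) is a quasi-periodic solution. Indeed, the planes are fixed, so the equation holds away from the integers. To remove an integer, take cut-off functions $0\le\eta_j\le1$ equal to $1$ near it, with shrinking supports and $\|\eta_j\|_{H^{1/2}}\to0$. For a test function $\varphi$, the pairing $\langle v\times v_s,\varphi\eta_j\rangle$ tends to zero, boundedly in $t$.

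\subsection{The Lax pair and the discriminant}

For $u\in\R^3$ put
\[
\hat u=\begin{pmatrix}u_3&u_1-iu_2\\u_1+iu_2&-u_3\end{pmatrix},\qquad\mbox{so that}\quad\hat u\hat w=u\cdot w+i\,\widehat{u\times w}.
\]
The matrix $\hat R=\hat e_3\hat a\in SU(2)$ satisfies $\hat R\hat u\hat R^{-1}=\widehat{Ru}$. We use the Lax pair of Takhtajan \cite{Tak} in the form
\begin{equation}\label{lax}
\phi_s=z\hat v\phi,\qquad\phi_t=V\phi,\qquad V=z\widehat{x_t}-2iz^2\hat v,\qquad z\in\mathbf C .
\end{equation}

Let $v=v(s)$ satisfy $|v|\le1$ and (\ref{qp}). Let $Y(s,s';z)\in SL_2(\mathbf C)$ be the transfer matrix of the first equation from $s$ to $s'$. It is entire in $z$, and it is continuous under weak$*$ convergence of $v$ by the Arzel\`a--Ascoli theorem. In the operator norm,
\begin{equation}\label{Yb}
1\le\|Y(s,s';z)\|\le\exp\Big(|\re z|\int_s^{s'}|v|\Big)\qquad(s\le s').
\end{equation}
Set $M(z)=\hat R^{-1}Y(0,2;z)$, so that $M^m=\hat R^{-m}Y(0,2m;z)$. The {\it discriminant} $\Delta=\operatorname{tr}M$ determines the spectral radius $\rho(z)\ge1$ of $M(z)$. For $\re z>0$ we define
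\[
\omega(z)=1-\frac{\log\rho(z)}{2\re z}\in[0,1].
\]

\begin{lm}\label{lmlax}
For a quasi-periodic solution and $z\in\mathbf C$, system {\rm(\ref{lax})} has an invertible matrix solution $\Phi\in\cC$. The discriminant is independent of $t$.
\end{lm}

\begin{pf}
Let $\beta\ge0$ be smooth with integral one and small support. Let $\Psi$ be the invertible solution of $\Psi_s=z\hat v\Psi$ normalized by $\int\beta\Psi\,ds=1$. Denote evaluation at time $t+h$ by a prime, and put
\[
D=h^{-1}(x'-x),\qquad Q_h=\Psi^{-1}\big(h^{-1}(\Psi'-\Psi)-z\hat D\Psi'\big).
\]
Then $\partial_sQ_h=z^2\Psi^{-1}(\hat v\hat D-\hat D\hat v')\Psi'$. As $h\to0$, this converges in $H^{-1}_\loc$ to
\[
2iz^2\Psi^{-1}\widehat{v\times x_t}\,\Psi=-2iz^2\Psi^{-1}\widehat{v_s}\,\Psi=-2iz^2\partial_s(\Psi^{-1}\hat v\Psi).
\]
Hence $h^{-1}(\Psi'-\Psi)=V\Psi+\Psi C_h+o(1)$ in $H^{-1}_\loc$, with matrices $C_h$ independent of $s$. Testing with $\beta$ gives $C_h\to C(t)=-\int\beta V\Psi\,ds$, which is continuous in $t$. Thus $\Phi=\Psi B(t)$ solves (\ref{lax}) if $B_t=-CB$ and $B(0)=1$.

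Every solution in $\cC$ is $\Phi$ times a constant right factor. Applying this to $\hat R^{-1}\Phi(s+2,t)$ shows that $M$ remains conjugate to a fixed matrix.
\end{pf}

The {\it direction} of $\phi\in\mathbf C^2\setminus\{0\}$ is the unit vector $n$ given by $\hat n=2\phi\phi^*/|\phi|^2-1$. We write $u^\perp=u-(u\cdot n)n$. If $\partial\phi=(\hat A+i\hat B)\phi$ with real vectors $A,B$, then
\begin{equation}\label{dir}
\partial\log|\phi|=A\cdot n,\qquad\partial n=2A^\perp+2n\times B .
\end{equation}
So for a nonzero solution of (\ref{lax}) with $\re z>0$, the function $\xi=\log|\phi|/\re z$ satisfies
\begin{equation}\label{xi}
\xi_s=n\cdot v,\qquad\xi_t=n\cdot x_t+4(\im z)\,\xi_s,\qquad|n_s|=2|z||v^\perp| .
\end{equation}
A {\it Floquet solution} is a nonzero solution with $\phi(s+2)=\mu\hat R\phi(s)$ and $|\mu|=\rho(z)$. One exists by Lemma \ref{lmlax}, and it is unique up to a factor when $\omega(z)<1$. It satisfies
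\begin{equation}\label{floq}
\begin{gathered}
n(s+2)=Rn(s),\qquad\xi(s+2)=\xi(s)+2(1-\omega(z)),\\
\int_0^2|n-v|^2ds=2\int_0^2(1-\xi_s)\,ds=4\omega(z).
\end{gathered}
\end{equation}

\subsection{Folds and the discriminant}

For $x\in X$ and $\re z>0$, put
\[
U(s,s';z)=\frac{\log\|Y(s,s';z)\|}{\re z},\qquad d(s,s')=\sup_{\re z>0}U(s,s';z).
\]
Then $d$ is a pseudo-metric. Letting $z\to+0$ and using (\ref{Yb}), we get
\begin{equation}\label{chord}
|x(s)-x(s')|\le d(s,s')\le|s-s'| .
\end{equation}
The next lemma is a form of the length conjecture for signatures, which grew out of \cite{HL} and is the subject of the recent work of Medwed \cite{Me}. We prove the version that we need.

\begin{lm}\label{lmfold}
{\rm(i)} As $\lambda\to\infty$, $U(s,s';\lambda e^{i\vartheta})\to d(s,s')$ in $L^1(-\frac\pi2,\frac\pi2)$ as a function of $\vartheta$.

{\rm(ii)} An interval $[p,q]$ is a fold if and only if $d(p,q)=0$.

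{\rm(iii)} $x\in X_*$ if and only if $\inf_{\re z>0}\omega(z)=0$. In that case $\liminf_{\lambda\to\infty}\omega(\lambda e^{i\vartheta})=0$ for every $|\vartheta|<\pi/2$.
\end{lm}

\begin{pf}
(i) The function $(d-U)\re z$ is nonnegative and superharmonic. The Poisson formula for the half disc of radius $\lambda$ gives, for every $z_0$,
\[
\limsup_{\lambda\to\infty}\frac2\pi\int_{-\pi/2}^{\pi/2}\big(d-U(\lambda e^{i\vartheta})\big)\cos^2\vartheta\,d\vartheta\le d-U(z_0).
\]
The infimum of the right-hand side is zero, and $U$ is bounded.

(ii) By \cite[Theorem 4]{HL}, all iterated integrals of a tree-like path of bounded variation vanish. Hence $Y(p,q;z)\equiv1$ on a fold, and $d(p,q)=0$.

For the converse, note that $2\log\|Y(s,s';z)\|$ is the distance between the cosets of $Y(0,s;z)^{-1}$ and $Y(0,s';z)^{-1}$ in the hyperbolic space $SL_2(\mathbf C)/SU(2)$. This space satisfies Gromov's four-point inequality up to an absolute constant. Divide by $\re z$ and use (i). For fixed $p$, with $h=d(p,\cdot)$ and $(s|s')=\frac12(h(s)+h(s')-d(s,s'))$, we obtain
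\[
(s|s')\ge\min\{(s|r),(r|s')\}\qquad\mbox{for all }s,r,s'.
\]
Iterating along finer and finer partitions of $[s,s']$ gives
\begin{equation}\label{tree}
d(s,s')\le h(s)+h(s')-2\min_{[s,s']}h .
\end{equation}
If $d(p,q)=0$, then (\ref{chord}) and (\ref{tree}) show that $[p,q]$ is a fold.

(iii) If $\inf\omega=0$, then $\|M^{2m}\|\ge\rho^{2m}$ gives $d(-2m,2m)=4m$ for all $m$. Hence $d(s,s')=|s-s'|$ for all $s,s'$, and there is no fold.

Conversely, suppose that there is no fold. Then $h=d(0,\cdot)$ is nondecreasing on $[0,\infty)$. Otherwise some set $\{h>c\}$ would have a bounded component, whose end points are at distance zero by (\ref{tree}). Now (\ref{chord}) and (\ref{tree}) give $|x(s')-x(s)|\le h(s')-h(s)$ for $0\le s\le s'$. Summing over partitions yields $d(0,4)=4$. Since $M^2=\Delta M-1$, we have $\|Y(0,4;z)\|\le3\rho e^{2\re z}$, and (i) implies $\inf\omega=0$.

Finally, suppose that $\omega\ge c>0$ far out on some ray. The subharmonic function $\log\rho-2(1-c)\re z$ is at most $2|z|$, is bounded above on the ray, and vanishes on the imaginary axis. By the Phragm\'en--Lindel\"of principle it is bounded above in the two sectors cut out by the ray. It is therefore nonpositive in the half plane, and $\inf\omega\ge c$.
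\end{pf}

\section{Approximation by Darboux transformations}

For $\alpha>0$ set
\[
\zeta=\frac{1-i}{2\alpha},\qquad\delta=\frac{\alpha^2}2 .
\]
Let $x$ be a quasi-periodic solution with $\omega(\zeta)<1$, and let $n$ be the direction of its Floquet solution at $\zeta$. We define
\[
x^+=x-\alpha n,\qquad G(z)=1-\alpha zL,\qquad L=i+\hat n .
\]
At each time, $x^+$ and $G$ depend only on the curve at that time. The following lemma is classical for smooth curves.

\begin{lm}\label{lmdar}
The curve $x^+$ is a quasi-periodic solution with the same discriminant as $x$, and $|v^+-n|=|v-n|$. If $\phi$ is a Floquet solution for $x$ at a real $k>0$, then $\phi^+=G(k)\phi$ is one for $x^+$.
\end{lm}

\begin{pf}
Write $w=x_t$. By (\ref{dir}),
\begin{equation}\label{ns}
\alpha n_s=v^\perp-n\times v,\qquad\alpha n_t=w^\perp-n\times w-2\alpha^{-1}v^\perp .
\end{equation}
Let $Ou=(u\cdot n)n+n\times u$ be the rotation by $\pi/2$ about $n$. Then $x^+\in\cC$, and
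\[
v^+=Ov,\qquad w^+=Ow+2\alpha^{-1}v^\perp .
\]
Thus $|v^+|=1$, $|v^+-n|=|v-n|$, and $w^+\cdot v^+=0$. Using $w\times v=v_s$ and (\ref{ns}), we find that both $w^+\times v^+$ and $v^+_s$ equal
\[
Ov_s+2\alpha^{-1}\big(|v^\perp|^2n-(v\cdot n)\,n\times v\big).
\]
Hence $w^+=v^+\times v^+_s$.

Next, we have $\widehat{Ou}\,L=L\hat u$ and $\widehat{v^\perp}L=-i(\hat v^+-\hat v)$. Comparing powers of $z$, these identities give
\[
G_s=z(\hat v^+G-G\hat v),\qquad G_t=V^+G-GV .
\]
Also $G(s+2)=\hat RG(s)\hat R^{-1}$, and $\det G=1-2i\alpha z-2\alpha^2z^2$ has no real zero. So $M^+$ is conjugate to $M$ for real $z$, and the remaining assertions follow.
\end{pf}

Fix $k\ge1$ with $\omega(k)\le1/2$, and fix $\chi\in C_c^\infty(\R)$. Let $\phi$ be a Floquet solution at $k$, let $\nu$ be its direction, and let $\xi=k^{-1}\log|\phi|$. We define
\[
F(x,\phi)=\int_\R x\,\chi(\xi)\xi_s\,ds,\qquad g(x,\phi)=-\int_\R(\chi(\xi)\nu)_s\times v\,ds .
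\]
By (\ref{floq}) and $|\xi_s|\le1$, the integrands are supported in an interval whose length depends only on $\chi$. In the rest of this section, $C$ and the constants in $O(\cdot)$ depend only on $k$, $\chi$, and $T$. We assume $\alpha\le\min\{T,1/(4k)\}$.

\begin{lm}\label{lmstep}
We have $\frac d{dt}F(x,\phi)=g(x,\phi)$, $|g(x,\phi)|\le C$, and
\[
|F(x^+,\phi^+)-F(x,\phi)-\delta g(x,\phi)|\le C\delta\big(\alpha+\sqrt{\omega(\zeta)}\big).
\]
\end{lm}

\begin{pf}
Since $k$ is real, $\xi_t=\nu\cdot x_t$. By (\ref{var}) and (\ref{key}),
\[
\frac{dF}{dt}=\int\chi(\xi)(\xi_sx_t-\xi_tv)\,ds=\int\chi(\xi)\,\nu\times v_s\,ds=g .
\]
The bound on $g$ follows from $|\nu_s|\le2k$.

Put $\kappa=n\cdot\nu$ and $\mathcal E=\alpha+|n-v|$. From $G^*G=1+2\alpha^2k^2-2\alpha k\hat n$ we get
\[
\eta:=\xi^+-\xi=-\alpha\kappa+\alpha^2k(1-\kappa^2)+O(\alpha^3).
\]
From $G=(1-i\alpha k)(1-\alpha k\hat n+O(\alpha^2))$ and (\ref{dir}) we get $\nu^+=\nu-2\alpha k(n-\kappa\nu)+O(\alpha^2)$. Therefore
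\[
\xi^+_s=\nu^+\cdot v^+=\nu\cdot v^+-2\alpha k(1-\kappa^2)+O(\alpha\mathcal E).
\]
Apply (\ref{var}) to the segment $(x-\theta\alpha n,\ \xi+\theta\eta)$, $0\le\theta\le1$. This gives
\[
F(x^+,\phi^+)-F(x,\phi)=\int_0^1\!\!\int\chi(\xi+\theta\eta)\big((1-\theta)H_0+\theta H_1\big)\,ds\,d\theta,
\]
where
\begin{align*}
H_0&=-\alpha\xi_sn-\eta v=-\alpha\,\nu\times(n\times v)-\alpha^2k(1-\kappa^2)n+O(\alpha^2\mathcal E),\\
H_1&=-\alpha\xi^+_sn-\eta v^+=-\alpha\,\nu\times(n\times v^+)+\alpha^2k(1-\kappa^2)n+O(\alpha^2\mathcal E).
\end{align*}
Both are $O(\alpha\mathcal E)$, so replacing $\chi(\xi+\theta\eta)$ by $\chi(\xi)$ changes the integrand by $O(\alpha^2\mathcal E)$. By (\ref{ns}), $n\times(v+v^+)=-\alpha n_s$, and hence
\[
\tfrac12(H_0+H_1)=\delta\,\nu\times n_s+O(\alpha^2\mathcal E).
\]
We integrate by parts and replace $n$ by $v$, which changes the integrand by $O(\alpha^2\mathcal E)$ once more. By (\ref{floq}), the integral of $\mathcal E$ over an interval of bounded length is at most $C(\alpha+\sqrt{\omega(\zeta)})$.
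\end{pf}

The discriminant is preserved, so we may iterate the transformation with the same $\zeta$. Let $f_m(t)$ be the value of $F$ at time $t$ on the $m$-th iterate of $(x,\phi)$.

\begin{pr}\label{prapp}
For $t\in[0,T]$, let $N$ be the integer part of $\max\{t-\alpha,0\}/\delta$. Then
\[
|f_0(t)-f_N(0)|\le C\big(\alpha+\sqrt{\omega(\zeta)}\big).
\]
\end{pr}

\begin{pf}
Set $\bar f_m(t)=\alpha^{-1}\int_t^{t+\alpha}f_m$. Since $|f_m'|\le C$, we have $|\bar f_m-f_m|\le C\alpha$ and $|\bar f_m''|\le C/\alpha$. We average the inequality of Lemma \ref{lmstep} in time and apply Taylor's formula. As $\delta/\alpha\le\alpha$, we obtain
\[
|\bar f_{m+1}(r)-\bar f_m(r+\delta)|\le C\delta\big(\alpha+\sqrt{\omega(\zeta)}\big)\qquad(0\le r\le T-\alpha-\delta).
\]
Take $r=(N-1-m)\delta$ and sum over $0\le m<N$. This bounds $|\bar f_N(0)-\bar f_0(N\delta)|$, and $|t-N\delta|\le2\alpha$ finishes the proof.
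\end{pf}

\section{Unique solvability of problem (\ref{slant})}

\subsection{Taking the limit}

We first show that $\xi$ stays close to the arc length parameter. This is where the reflection symmetry is used.

\begin{lm}\label{lmxi}
Let $x$ be a solution of {\rm(\ref{slant})}, let $k\ge4$, and suppose $\omega(k)\le1/2$. Let $\phi$ be a Floquet solution at $k$ with $|\phi(0,0)|=1$. Then
\[
|\xi(s,t)-s|\le3\omega(k)+1/k\qquad(|s|\le2,\ t\in[0,T]).
\]
\end{lm}

\begin{pf}
We have $v(-s)=R_av(s)$ and $x_t(-s)=-R_ax_t(s)$. Moreover, $\hat a\hat u\hat a=\widehat{R_au}$ and $\hat e_2\overline{\hat u}\hat e_2=-\hat u$. Therefore
\[
\phi^\flat(s,t)=\hat a\hat e_2\overline{\phi(-s,t)}
\]
also solves (\ref{lax}) at $k$. The coefficients of (\ref{lax}) are traceless, so $\det(\phi,\phi^\flat)$ is constant. At $s=0$ its modulus is $|\phi(0,t)|^2D(t)$, where $D=|\det(u,u^\flat)|\le1$ and $u,u^\flat$ are the unit vectors along $\phi(0,t),\phi^\flat(0,t)$.

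For $Y=Y(0,2;k)$ we have $|Yu|=\rho$, $|Yu^\flat|=\rho^{-1}$, and $\|Y\|\le e^{2k}$. After a change of phase, $|u-u^\flat|\le\sqrt2D$. Thus $\rho-\rho^{-1}\le\sqrt2e^{2k}D$. Since $\rho=e^{2k(1-\omega(k))}\ge2$, it follows that
\[
\tfrac12e^{-2k\omega(k)}\le D(t)\le1 .
\]
Hence $|\xi(0,t)|\le\omega(k)+1/k$. Finally, $1-\xi_s$ is nonnegative and has integral $2\omega(k)$ over a period.
\end{pf}

\begin{pr}\label{prconv}
Let $x^j$ be solutions of {\rm(\ref{slant})} on $[0,T]$ whose initial data converge in $X$ to $x_0\in X_*$. Then $x^j$ converges in $C([0,T];X)$. At every time the limit has the discriminant of $x_0$, and so belongs to $X_*$.
\end{pr}

\begin{pf}
Fix $s_0\in[0,1]$ and $0<\varepsilon<1/4$. By Lemma \ref{lmfold}(iii), there is a real $k$ with $3\omega(k)+1/k<\varepsilon$ for $x_0$. The same inequality then holds for $x^j$ with $j$ large.

Choose $\chi$ supported in $[s_0-\varepsilon,s_0+\varepsilon]$, with $0\le\chi\le1/\varepsilon$ and integral one. Normalize the Floquet solution $\phi^j$ as in Lemma \ref{lmxi}. By that lemma and (\ref{floq}), $\chi(\xi^j)$ vanishes unless $|s-s_0|\le2\varepsilon$. Since $\int\chi(\xi^j)\xi^j_s\,ds=1$, we get
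\[
|f^j_0(t)-x^j(s_0,t)|\le8\varepsilon .
\]

Now $k$ and $\chi$ are fixed. Applying Lemma \ref{lmfold}(iii) on the ray $\vartheta=-\pi/4$, we choose a small $\alpha$ for which $\omega(\zeta)<1$ and the bound in Proposition \ref{prapp} is less than $\varepsilon$. This holds for $x_0$, and hence for $x^j$ with $j$ large. Thus
\[
|x^j(s_0,t)-f^j_N(0)|\le9\varepsilon,
\]
where $N=N(t)\le T/\delta$ does not depend on $j$.

For each $N$, the sequence $f^j_N(0)$ converges. Indeed, at $t=0$ the matrices $M(\zeta)$ and $M(k)$ converge, and the eigenvalues of each limit have distinct moduli. Hence $n^j$, and $\phi^j$ with a suitable phase, converge locally uniformly. It follows that $(x^j)^+$ converges in $H^1_\loc$ and $(\phi^j)^+$ converges locally uniformly. The discriminants are unchanged, so the argument can be repeated $N$ times.

Consequently $x^j(s_0,t)$ is a Cauchy sequence, uniformly in $t$. The curves are $1$-Lipschitz in $s$, so they converge uniformly on $\bar I\times[0,T]$ to some $x$.

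If $t_j\to t$, then $v^j(t_j)\to v(t)$ weakly$*$. So $v(t)$ has the discriminant of $x_0$, and (\ref{Yb}) gives
\[
\int_0^2|v(s,t)|\,ds\ge2(1-\inf\omega)=2 .
\]
Hence $|v(t)|=1$, and the convergence is strong in $L^2$. As $t_j\to t$ was arbitrary, $x^j\to x$ in $C([0,T];X)$.
\end{pf}

Interlacing two sequences shows that the limit depends only on $x_0$. We denote it by $S_tx_0$. A diagonal argument shows that $x_0\mapsto S_tx_0$ is continuous from $X_*$ to $C([-T,T];X_*)$. Applying Proposition \ref{prconv} to time translates of the $x^j$ gives the group law. By Lemma \ref{lmfold}(iii),
\[
X_*=\bigcap_m\bigcup_z\{x:\omega(z)<1/m\}
\]
is a $G_\delta$ set. It is dense because it contains $X^\infty$.

\subsection{Estimates of the solution in $H^\sigma$}

In this subsection $\|\cdot\|$ is the norm of $L^2(0,2)$. For a unit vector field $v$ satisfying (\ref{qp}), set
\[
E_v(k)=\min_y\big(k^2\|v-y\|^2+\|y_s\|^2\big),
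\]
where $y\in H^1_\loc$ ranges over the fields satisfying (\ref{qp}). Let $\lambda_m^2$, with $\lambda_m\ge0$, be the eigenvalues of $-\partial_s^2$ under the condition (\ref{qp}). Let $v_m$ be the coefficients of $v$ in an orthonormal eigenbasis. Then, for $0<\sigma<1$ and $\Lambda\ge1$,
\begin{equation}\label{E}
\begin{gathered}
E_v(k)=\sum_m\frac{k^2\lambda_m^2}{k^2+\lambda_m^2}|v_m|^2,\\
\int_\Lambda^\infty E_v(k)k^{2\sigma-3}dk\asymp\sum_m\lambda_m^2(\Lambda+\lambda_m)^{2\sigma-2}|v_m|^2,
\end{gathered}
\end{equation}
with constants depending only on $\sigma$. We compare $E_v$ with the conserved quantity $\omega$, in the spirit of \cite{KVZ,KT}.

\begin{lm}\label{lmE}
Let $k\ge1$. Then $E_v(k)\le20k^2\omega(k)$. If $E_v(k)\le k/20$, then $k^2\omega(k)\le7E_v(k)$.
\end{lm}

\begin{pf}
For the first inequality, take $y=n$ and use (\ref{floq}) and $|n_s|\le2k|n-v|$.

For the second, write $E=E_v(k)$ and let $y$ be the minimizer. The periodic function $\psi=|y|-1$ satisfies
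\[
\|\psi\|_{L^\infty}^2\le\tfrac12\|\psi\|^2+2\|\psi\|\|\psi_s\|\le\frac{3E}{2k}<\frac14 .
\]
Replacing $y$ by $y/|y|$, we obtain a unit field with $k^2\|v-y\|^2+\|y_s\|^2\le4E$.

Let $n$ be the direction of any nonzero solution of $\phi_s=k\hat v\phi$, so that $n_s=2kv^\perp$. Put $u=1-n\cdot y$ and $q=|y^\perp|$, so that $q^2=u(2-u)$. Since $y\cdot y_s=0$, we have $|n\cdot y_s|\le q|y_s|$. Hence
\[
u_s\le-2kq^2+q\big(2k|v-y|+|y_s|\big)\le-kq^2+b,\qquad b=\frac{(2k|v-y|+|y_s|)^2}{4k},
\]
and $\int_0^2b\,ds\le5E/k\le1/4$.

If $u(0)\le1/2$, then $u\le3/4$ on $[0,2]$. So $q^2\ge u$ there, and $u(2)\le\frac12e^{-2k}+\frac14\le\frac12$. Thus $n(0)\mapsto R^{-1}n(2)$ maps a closed spherical cap into itself, and it has a fixed point by Brouwer's theorem. For the corresponding solution $u(0)=u(2)$, and therefore
\[
\|n-y\|^2=2\int_0^2u\,ds\le10E/k^2,\qquad\|n-v\|^2\le28E/k^2 .
\]
Here $\phi(0)$ is an eigenvector of $M(k)$, so $\log\rho(k)\ge k\int_0^2n\cdot v\,ds$. This means $4\omega(k)\le\|n-v\|^2$.
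\end{pf}

By (\ref{E}), $E_v(k)/k\to0$ as $k\to\infty$, uniformly for $v$ in a compact subset of $H^{1/2}(-1,2)$. Lemmas \ref{lmE} and \ref{lmfold} therefore give $X^{1/2}\subset X_*$. We have now proved all of Theorem \ref{TH2} except the ``only if'' part.

\medskip
\begin{pf}[Proof of Theorem {\rm\ref{TH1}(i)}]
For uniqueness, apply Proposition \ref{prconv} to a sequence alternating between two solutions with the same datum.

For existence, let $x_0^j\in X^\infty$ converge to $x_0$ in $X^\sigma$. We claim that the set
\[
\{v^j(t):j\ge1,\ |t|\le T\}
\]
is relatively compact in $H^\sigma(-1,2)$.

Suppose first that $1/2\le\sigma<1$. By Lemma \ref{lmE} and the conservation of $\omega$, there is $k_0$ such that
\[
E_{v^j(t)}(k)\le140E_{v^j(0)}(k)\qquad(k\ge k_0,\ j\ge1,\ t\in\R).
\]
By (\ref{E}), a set of unit fields is relatively compact in $H^\sigma$ exactly when the integral in (\ref{E}) tends to zero uniformly as $\Lambda\to\infty$. This proves the claim, even with $t$ ranging over $\R$.

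Suppose next that $\sigma\ge1$. Define a frame by $e_s=-(v_s\cdot e)v$, with $e(0,t)$ a fixed unit vector orthogonal to $a$, and put
\[
\psi=v_s\cdot e+i\,v_s\cdot(v\times e).
\]
By the reflection symmetry, $\psi$ is even about $0$ and $1$, and hence $2$-periodic. For solutions in $X^3$, the Hasimoto transformation \cite[Section 3.1]{A2} shows that $\psi$, multiplied by a unimodular function of $t$, is a $C_tH^2$ solution of
\[
iq_t+q_{ss}+\tfrac12|q|^2q=0 .
\]
By Bourgain \cite{B}, this equation is globally well-posed in $H^{\sigma-1}(\R/2\mathbf Z)$, with continuous dependence on the data. The frame satisfies a linear ordinary differential equation whose coefficients are given by $v_s$, and also one whose coefficients are given by $\psi$. Hence $v\mapsto\psi$ is continuous from $H^\sigma_\loc$ to $H^{\sigma-1}_\loc$, and $\psi\mapsto v$ is continuous in the opposite direction. So $\psi^j(0)$ converges in $H^{\sigma-1}$, the set $\{\psi^j(t)\}$ is relatively compact there, and the claim follows.

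The claim and Proposition \ref{prconv} give $x^j\to S_tx_0$ in $C([-T,T];X^\sigma)$. Since $v\times v_s$ depends continuously on $v\in H^{1/2}_\loc$, the limit is a solution. Continuous dependence on $x_0\in X^\sigma$ follows by a diagonal argument.
\end{pf}

\section{Initial data with a fold}

Throughout this section, $x^j$ are solutions of (\ref{slant}) which converge to some $x$ in $C([0,T];X)$. We write $U_t$ and $d_t$ for the functions of Section 3.3 associated with $x(t)$. We shall show that $U_t$ is transported along the filament at a speed proportional to $\im z$. Since this speed is unbounded, $d_t$ must be translation invariant.

\begin{lm}\label{lmtr}
Fix $t_0\in[0,T)$, $h>0$, $s,s'\in\R$, and $0<\vartheta<\pi/2$. Put $z=\lambda e^{i\vartheta}$ and $c=4\im z$. Then
\[
U_{t_0+h/c}(s,s';z)-U_{t_0}(s+h,s'+h;z)\to0\qquad(\lambda\to\infty).
\]
\end{lm}

\begin{pf}
Take $\lambda_m\to\infty$. Choose $j_m\to\infty$ so fast that replacing $x$ by $x^{j_m}$ changes both terms by at most $1/m$. Let $\phi_m$ be any solution of (\ref{lax}) for $x^{j_m}$ and $z_m$, with $|\phi_m(0,t_0)|=1$. We regard $\xi_m$ as a function of $s$ and $\theta=c(t-t_0)\in[0,h]$. Since $U(s,s';z)$ is the maximum of $\xi(s')-\xi(s)$ over all $\phi$, it suffices to prove
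\begin{equation}\label{goal}
\xi_m(s,h)-\xi_m(s+h,0)\to0\qquad\mbox{for every }s .
\end{equation}

Uniformly in $\theta$, the curves $x^{j_m}$ converge in $H^1_\loc$ to $x_*=x(t_0)$. Let $s_0$ be a Lebesgue point of $v_*=\partial_sx_*$, and set
\[
e=v_*(s_0),\qquad K=[s_0-2r,s_0+2r],\qquad\varepsilon_r=\frac1r\int_K|v_*-e|\,ds .
\]
Then $|e|=1$, and $\varepsilon_r\to0$ as $r\to0$. Let $\chi_r$ be an even mollifier supported in $[-r,r]$, and put $p=e\cdot(x^{j_m}-x_*(s_0))$. Below, $o(1)$ refers to $m\to\infty$ with $r$ fixed, and we drop the index $m$ inside integrals.

On $K$ we have $|p-(s-s_0)|\le r\varepsilon_r+o(1)$. So for small $r$ and large $m$, $\chi_r(p)$ vanishes near the ends of $K$, and
\begin{equation}\label{ker}
\|\chi_r(p)p_s-\chi_r(s-s_0)\|_{L^1(K)}\le C\varepsilon_r+o(1).
\end{equation}
Let $A=\int_K\xi\,\chi_r(p)p_s\,ds$. Then $A=\xi_m(s_0,\theta)+O(r)$. By (\ref{var}), (\ref{xi}), and (\ref{key}),
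\[
\frac{dA}{d\theta}=\int_K\chi_r(p)p_s\xi_s\,ds+\frac1c\int_K\chi_r(p)\,(n\times e)\cdot(v-e)_s\,ds .
\]
Integrating by parts and using $|n_s|\le2\lambda$, we bound the last term by
\[
Cc^{-1}(r^{-1}+\lambda)(\varepsilon_r+o(1))\le C\varepsilon_r+o(1).
\]
Together with (\ref{ker}), this gives
\begin{equation}\label{tr}
\xi_m(s_0,\theta_2)-\xi_m(s_0,\theta_1)=\int_{\theta_1}^{\theta_2}(\chi_r*\partial_s\xi_m)(s_0,\theta)\,d\theta+O(r+\varepsilon_r)+o(1),
\end{equation}
uniformly in $\theta_1$ and $\theta_2$.

We have $|\partial_s\xi_m|\le1$, and the Lebesgue points are dense. So (\ref{tr}) shows that the $\xi_m$ are asymptotically equicontinuous. Every subsequence therefore has a further subsequence converging locally uniformly to a Lipschitz function $\xi_\infty$. Letting $m\to\infty$ and then $r\to0$ in (\ref{tr}), we get $\partial_\theta\xi_\infty=\partial_s\xi_\infty$ almost everywhere. This proves (\ref{goal}).
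\end{pf}

\begin{pf}[End of the proof of Theorem {\rm\ref{TH2}}]
Integrate the limit in Lemma \ref{lmtr} over $t_0\in[t_1,t_2]\subset[0,T)$ and $\vartheta\in[\pi/6,\pi/3]$. The integrands are bounded by $|s-s'|$, and $h/c\to0$ uniformly. By Lemma \ref{lmfold}(i) and dominated convergence,
\[
\int_{t_1}^{t_2}d_t(s,s')\,dt=\int_{t_1}^{t_2}d_t(s+h,s'+h)\,dt .
\]
Taking $s,s',h$ rational and using continuity in these variables, we see that $d_t$ is translation invariant for almost every $t$.

Fix such a $t$. If $x(t)$ had a fold, it would have arbitrarily short folds $[p,q]$. By Lemma \ref{lmfold}(ii) and (\ref{chord}), each difference $q-p$ would be a period of $x(t)$. Then $x(t)$ would be constant, which is absurd. Hence $x(t)\in X_*$. Since $x(t)$ and $x_0$ have the same discriminant, Lemma \ref{lmfold}(iii) gives $x_0\in X_*$.
\end{pf}

\begin{pf}[Proof of Theorem {\rm\ref{TH1}(ii)}]
Let $x_0(0)=0$, and let $v_0$ equal $a$, $-a$, and $e_3$ on the three consecutive thirds of $I$. Then $[0,2/3]$ is a fold. Smooth each jump within the unit sphere on an interval of length $1/j$, using a fixed rescaled profile. This gives $x_0^j\in X^\infty$ with $x_0^j(0)=0$ and
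\[
\|v^j_0-v_0\|_{H^\sigma(I)}=O(j^{\sigma-1/2})\qquad(0\le\sigma<1/2).
\]

Suppose that $v^j$ converges in $C([0,T];L^2(I))$. Put $p^j=a\cdot x^j=\int_0^sa\cdot v^j$, and take $\chi\in C_c^\infty(0,1/4)$ with integral one. For some $T'>0$ and all large $j$, we have $p^j(1/3,t)>1/4$ for $t\le T'$. On $[0,T']$, (\ref{var}) and (\ref{key}) show that $B^j=\int_0^{1/3}x^j\chi(p^j)p^j_s\,ds$ satisfies
\[
\frac{dB^j}{dt}=-\int_0^{1/3}\chi'(p^j)p^j_s\,a\times v^j\,ds .
\]
So $B^j$ converges uniformly on $[0,T']$. The difference $B^j-x^j(0,t)$ is a continuous function of $v^j(t)\in L^2(I)$, and hence $x^j(0,t)$ converges uniformly as well. Thus $x^j$ converges in $C([0,T'];H^1(I))$, which contradicts Theorem \ref{TH2}.
\end{pf}

\end{document}
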